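\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,times,a4wide}

\newcommand\Walksat{\texttt{Walksat}}
\newcommand\PHI{\mathbf{\Phi}}
\newcommand\PPHI{\widehat{\mathbf{\Phi}}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\eul{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\pr{\mathrm{P}}
\newcommand\Po{\mathrm{Po}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\whp{w.h.p.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\qed{\hfill$\Box$\medskip}
\newenvironment{proof}[1][Proof]{\noindent\emph{#1.}\ }{\qed}

\begin{document}

\title{\bf The Threshold of Walksat on Random Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a random $k$-SAT formula with $n$ variables and $m\sim\rho\cdot 2^kn/k$ clauses, where $k$ is large.
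We prove that the \Walksat\ algorithm has a sharp threshold at $\rho=1$, as predicted by Semerjian and Monasson (2003).
For a suitable constant $K$, its running time is linear \whp\ if $\rho\leq1-K\ln^2k/k$ and exponential \whp\ if $\rho\geq1+K\ln^2k/k$.
Previously, success was known for $\rho\leq1/25$ (Coja-Oghlan and Frieze 2014) and failure for $\rho\geq195\ln^2k$ (Coja-Oghlan, Haqshenas and Hetterich 2017).
We also determine, asymptotically in $k$, the number of flips below the threshold and the exponent of the success probability from a random start above it.
\end{abstract}

\section{Introduction}

Let $\PHI$ be a $k$-CNF over $n$ variables with $m=\lceil rn\rceil$ clauses, whose $km$ literals are drawn uniformly and independently.
We parametrize the density as
$$r=\rho\cdot2^k/k.$$
A statement holds \emph{with high probability} (\whp) if its probability tends to one as $n\to\infty$ with $k$ and $\rho$ fixed.

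The \Walksat\ algorithm~\cite{Papadimitriou,Schoning} maintains a truth assignment.
While some clause is unsatisfied, it selects such a clause uniformly at random, selects one of its $k$ positions uniformly at random, and flips the variable in that position.
We write $T$ for the number of flips until all clauses are satisfied, with $T=\infty$ if this never happens.
The initial assignment may be chosen in any way that is independent of $\PHI$.
Thus, both the all-true start of~\cite{CF} and the uniformly random start of~\cite{CHH,Schoning} are covered.

Coja-Oghlan and Frieze~\cite{CF} proved that $T\leq\lceil n/k\rceil$ \whp\ if $\rho\leq1/25$ and $k$ is large.
Coja-Oghlan, Haqshenas and Hetterich~\cite{CHH} proved that $T$ is exponential \whp\ if $\rho\geq195\ln^2k$.
Statistical mechanics calculations place the transition at $\rho=1+o_k(1)$~\cite{BHW,SM}.
The goal of this paper is to prove both halves of this prediction.
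The first half reads as follows.

\begin{theorem}\label{Thm_pos}
There are constants $K,k_0$ such that for all $k\geq k_0$ and $0<\rho\leq1-K\ln^2k/k$ \whp
$$\left|T-\frac nk\ln\frac1{1-\rho}\right|\leq\frac{K\ln^2k}{(1-\rho)k}\cdot\frac nk.$$
\end{theorem}

In particular, $n\ln(k)/k$ flips suffice throughout this range.
The $\lceil n/k\rceil$ flips allowed in~\cite{CF} suffice for any fixed $\rho<1-1/\eul$ once $k$ is large.

For $\mu>1$ let $\psi(\mu)$ be the positive solution of $1-\psi=\exp(-\mu\psi)$, i.e., the survival probability of a Galton--Watson process with offspring distribution $\Po(\mu)$.
Set $\psi(1)=0$ and
$$\zeta(\rho)=\int_1^\rho\psi(\mu)\dd\mu\qquad(\rho>1).$$

\begin{theorem}\label{Thm_neg}
For any $0<\eta<1$ and $\rho_0>1$ there are $K,k_0$ such that for all $k\geq k_0$ and $\rho\geq1+K\ln^2k/k$ the formula $\PHI$ satisfies \whp
$$\pr[T\leq\omega\mid\PHI]\leq\omega\cdot\exp\left(-(1-\eta)\,\zeta(\min\{\rho,\rho_0\})\,\frac nk\right)\qquad\mbox{for all }\omega\geq1.$$
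\end{theorem}

Hence, the change from linear to exponential time occurs at $m/n=(1+O(\ln^2k/k))\,2^k/k$.
The exponent $\zeta$ in Theorem~\ref{Thm_neg} cannot be improved.

\begin{theorem}\label{Thm_exp}
For any $\eta>0$ and $\rho>1$ there is $k_0$ such that for all $k\geq k_0$ the following holds \whp\
If \Walksat\ starts from a uniformly random assignment, then
$$\pr[T\leq n\mid\PHI]\geq\exp\left(-(\zeta(\rho)+\eta)\,\frac nk\right).$$
\end{theorem}

Thus, for fixed $\rho>1$, restarting \Walksat\ from a random assignment every $n$ flips finds a solution in time $\exp((\zeta(\rho)+o_k(1))n/k)$, and no other restart period has a smaller exponent.
For a single run without restarts we prove only the lower bound.
Our results say nothing about small $k$.

\subsubsection*{Related work.}
Before~\cite{CF}, \Walksat\ was known to succeed for $m/n=O(2^k/k^2)$~\cite{CFFKV}.
For $k=3$ it runs in linear time if $m/n<1.63$~\cite{AB}, and for $k=2$ it does so up to the satisfiability threshold~\cite{BCCGHZ}.
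To our knowledge, the bounds of~\cite{CF} and~\cite{CHH} were the best available for large $k$.

For comparison, {\tt UnitClause} succeeds with non-vanishing probability up to $\rho\sim\eul/2$~\cite{ChaoFranco}.
The algorithm {\tt Fix} succeeds up to $\rho\sim\ln k$~\cite{Fix}, the density beyond which the set of solutions is known to shatter~\cite{ACO}.
Theorem~\ref{Thm_neg} shows that \Walksat\ fails before either of these algorithms, and a factor $\ln k$ short of shattering.

Semerjian and Monasson~\cite{SM} and, independently, Barthel, Hartmann and Weigt~\cite{BHW} studied \Walksat\ by non-rigorous approximations that ignore the memory of the process.
They obtained the threshold $(2^k-1)/k$, a differential equation for the number of unsatisfied clauses, and estimates of the exponent above the threshold.
Equation~(\ref{eqODE}) below is a rigorous large-$k$ counterpart of their solution of that equation.

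Our proofs build on two earlier arguments.
From~\cite{CF} we take the idea of setting aside a recursively closed set of exceptional clauses and matching these to variables by expansion.
The charging argument in Section~\ref{Sec_repeats} refines the injection from flipped variables to clauses in that paper.
From~\cite{CHH}, which in turn adapts~\cite{GS,RV}, we take the idea of proving a statement about all assignments by considering many distant assignments at once.
While~\cite{CHH} takes a union bound over such tuples, we generate them by independent runs of the algorithm.

\section{Preliminaries}\label{Sec_pre}

Let $V$ be the set of variables, and let $\cC$ be the set of all $(2n)^k$ possible clauses.
For an assignment $\sigma$ let $\cU(\sigma)\subset\cC$ consist of the $n^k$ possible clauses that $\sigma$ does not satisfy.
For a set $Z$ of clauses let $V(Z)$ be the set of variables that occur in $Z$.
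Throughout,
$$N=n/k,\qquad\eps=\ln^2k/k,\qquad h=2\lceil10N\ln k\rceil.$$
Observe that $h/k$ and $h^2/n$ are both $O(\eps N)$.
The constants in $O(\cdot)$ never depend on $n$, $k$ or $K$, whereas $o(\cdot)$ refers to $n\to\infty$ with everything else fixed.
We choose $K$ large, then $k_0$ large, and we always assume that $n$ is large enough.

In the \emph{Poisson formula} $\PPHI$ with parameter $\rho$, each $C\in\cC$ appears $X_C$ times, where the $X_C$ are independent Poisson variables with mean $\lambda=\rho N/n^k$.
With probability at least $1/n$ this formula has exactly $m$ clauses, and in that case it is distributed as $\PHI$ up to the order of the clauses.
Hence, for any event $\mathcal E$ that concerns the formula and the algorithm and ignores that order,
\begin{equation}\label{eqPoisson}
\pr_{\PHI}[\mathcal E]\leq n\cdot\pr_{\PPHI}[\mathcal E].
\end{equation}

If $\rho>k$, then the expected number $2^n(1-2^{-k})^m$ of satisfying assignments is $o(1)$, and Theorem~\ref{Thm_neg} is trivial.
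We therefore assume that $\rho\leq k$.
Call a formula \emph{$\gamma$-expanding} if it has at most $2^kn$ clauses and any $s\leq n/k^{3/2}$ of them contain at least $(1-\gamma)ks$ distinct variables.
For $\gamma<1/2$ no clause appears twice in such a formula.
The following is a variant of~\cite[Lemma~2.3]{CF}.

\begin{lemma}\label{Lemma_exp}
For any $0<\gamma<1$ and $k\geq k_0(\gamma)$ the formula $\PHI$ is $\gamma$-expanding \whp
\end{lemma}
\begin{proof}
Fix $s$ clauses, let $z=ks/n\leq k^{-1/2}$, and expose their $ks$ variables one at a time.
Each coincides with an earlier one with probability at most $z$.
Hence, more than $\gamma ks$ coincidences occur with probability at most $2^{ks}z^{\gamma ks}$.
For large $k$, the expected number of offending sets of size $s$ is thus at most
$$\left(\frac{\eul m}s\,2^kz^{\gamma k}\right)^s\leq\left(\eul k4^kz^{\gamma k-1}\right)^s\leq(ks/n)^s.$$
The sum of these bounds over $1\leq s\leq n/k^{3/2}$ is $o(1)$.
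\end{proof}

The next bound is the maximal inequality for the exponential supermartingale of a counting process (e.g., \cite[Chapter~VI]{Bremaud}).

\begin{lemma}\label{Lemma_mart}
Let $Y$ be a counting process with bounded intensity $g(t)$ with respect to a filtration $(\cF_t)_{t\geq0}$, and let $\theta(t)$ be bounded and predictable.
Then for any $y>0$,
$$\pr\left[\sup_{t\geq0}\left(\int_0^t\theta(u)\dd Y(u)-\int_0^t(\eul^{\theta(u)}-1)g(u)\dd u\right)\geq y\ \Big|\ \cF_0\right]\leq\eul^{-y}.$$
\end{lemma}

The inverse function of $\psi$ is $\mu=\sum_{j\geq0}\psi^j/(j+1)$.
Therefore, $\psi$ is increasing and concave, and $\psi(\mu)\geq1-1/\mu$.
Consequently,
\begin{equation}\label{eqzeta}
\frac{\delta^2}{2(1+\delta)}\leq\frac{\delta\,\psi(1+\delta)}2\leq\zeta(1+\delta)\leq\delta\,\psi(1+\delta)\leq\delta\qquad(\delta>0).
\end{equation}

Finally, for Theorem~\ref{Thm_exp} only, we use that the number of satisfying assignments is close to its expectation.

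\begin{theorem}[{\cite[Lemma~22]{ACO}, \cite{ACR}; see also \cite[Section~2]{CHH}}]\label{Thm_count}
For any $\rho,\eta>0$ and $k\geq k_0(\rho,\eta)$ the formula $\PHI$ has at least $2^n\exp(-(\rho+\eta)N)$ satisfying assignments \whp
\end{theorem}

\section{Outline of the analysis}\label{Sec_outline}

The heuristic behind the threshold is simple.
Suppose that $uN$ clauses are unsatisfied.
A flip repairs the chosen clause and about $u$ others, and it breaks about $\rho$ clauses.
The drift is thus $\rho-1-u$, which drives $u$ to zero if and only if $\rho<1$.
This reasoning breaks down when \Walksat\ returns to a variable or a clause that it has used before.
We control such returns on every expanding formula, and we treat all other steps by an exact computation in the Poisson model.

It is convenient to work in continuous time.
Give each clause of the formula a Poisson clock of rate one.
When the clock of an unsatisfied clause rings, flip the variable in a random position of that clause.
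The resulting sequence of assignments is that of \Walksat.
A \emph{run} is this process, cut off at its $h$th step.
Let $t_j$, $C_j$, $v_j$ and $\sigma_j$ be the time, the clause, the variable and the resulting assignment of step $j$.
Let $t_0=0$, and let $\sigma(t)$ be the assignment at time $t$.
If $T<h$, then the run rests at $\sigma_T$ forever, and we set $t_j=\infty$ for $T<j\leq h$.

Given sets $\cK\subset\cC$ and $W\subset V$, we call a clause \emph{known} at time $t$ if it lies in $\cK$ or the run has chosen it before time $t$.
Step $j$ is
\begin{itemize}
\item \emph{stale} if $C_j$ is known at time $t_j$, and \emph{fresh} otherwise;
\item a \emph{repeat} if $v_j\in W\cup\{v_1,\ldots,v_{j-1}\}$.
\end{itemize}
Let $D(s,s')$, $S(s,s')$ and $R(s,s')$ count the fresh steps, the stale steps and the repeats $j$ with $s<j\leq s'$.
Let $R^*$ be the total number of fresh repeats.
Unless stated otherwise, $W=\emptyset$.
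In Section~\ref{Sec_repeats} we show that stale steps add few repeats.

\begin{proposition}\label{Prop_repeats}
Let $0<\alpha<1$, $\gamma=\eul^{-2/\alpha}/4$ and $k\geq k_0(\alpha)$.
Fix a $\gamma$-expanding formula, an initial assignment, sets $\cK$ and $W$ with $|W|\leq h$, and $y>0$.
With probability at least $1-h^2\eul^{-y}$ the run satisfies
\begin{equation}\label{eqrepeats}
R(s,s')\leq2R^*+\alpha\bigl(S(s,s')+y\bigr)+\frac{2h}{\gamma k}\qquad\mbox{for all }0\leq s\leq s'\leq h.
\end{equation}
\end{proposition}

For $C\in\cC$ let $\ell_t(C)$ be the amount of time in $[0,t]$ during which $C$ is unsatisfied.
This is defined whether or not $C$ belongs to the formula.
The \emph{weight} of the run is
$$w(t)=\lambda\sum_{C\in\cU(\sigma(t))}\exp(-\ell_t(C)).$$
As we will see, this is essentially the expected number of unsatisfied clauses that the run has not yet discovered.
We have $0\leq w(t)\leq w(0)=\rho N$, and $w'=-w$ between steps.
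Let $w_j=w(t_j)$, with $w_j=0$ if $t_j=\infty$, and let $J_j=w(t_j)-w(t_j-)$ be the jump at step $j$.
Then
\begin{equation}\label{eqLambda}
\Lambda(s,s'):=\int_{t_s}^{t_{s'}}w(t)\dd t=w_s-w_{s'}+\sum_{s<j\leq\min\{s',T\}}J_j.
\end{equation}

\begin{proposition}\label{Prop_weight}
Every step satisfies $|J_j|\leq\rho$.
If step $j$ is not a repeat, then
$$J_j=\rho-w(t_j-)/N+O(\rho h/n).$$
\end{proposition}

We will need the probabilistic meaning of $w$ for several runs at once.
Let $\Psi$ be a fixed formula.
Perform a sequence of runs on $\PPHI\wedge\Psi$ from one fixed assignment, independently given $\PPHI$, and focus on one of these runs.
Let $\cK$ consist of the clauses of $\Psi$ and the clauses chosen in the earlier runs.
Let $\cF_t$ be generated by the earlier runs and by the present run up to time $t$.
The formula $\PPHI$ itself is not revealed.
Let $\cO_s$ be the set of all $C\in\cC$ that are unsatisfied both at some time in an earlier run and at some time $t\geq t_s$ in the present run.

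\begin{proposition}\label{Prop_int}
With respect to $(\cF_t)$ the fresh steps have an intensity $w^*(t)\leq w(t)$, and the following holds with $\Lambda^*(s,s')=\int_{t_s}^{t_{s'}}w^*(t)\dd t$.
\begin{enumerate}
\item If $\PPHI\wedge\Psi$ has at most $2^kn$ clauses, then $\Lambda(s,s')-\Lambda^*(s,s')\leq\lambda|\cO_s|+o(1)$.
\item The intensity of the fresh repeats integrates to $O(\rho\eps N)$ with certainty.
\end{enumerate}
\end{proposition}

We prove Propositions~\ref{Prop_weight} and~\ref{Prop_int} in Section~\ref{Sec_weight}.

\medskip
\begin{proof}[Proof of Theorem~\ref{Thm_pos} (assuming Propositions~\ref{Prop_repeats}--\ref{Prop_int})]
Consider a single run with $\Psi$ and $\cK$ empty, and let $\alpha=1/2$.
By~(\ref{eqLambda}) and Proposition~\ref{Prop_weight} we have $\Lambda(0,h)\leq N+h$.
Apply Lemma~\ref{Lemma_mart} with $y=n^{1/3}$ to the fresh repeats (with $\theta=1$) and to the fresh steps (with $\theta=\pm n^{-1/3}$).
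Apply Proposition~\ref{Prop_repeats} with the same $y$.
The failure probabilities are $o(1/n)$.
Hence, by Proposition~\ref{Prop_int}, Lemma~\ref{Lemma_exp} and~(\ref{eqPoisson}), \whp\ the run on $\PHI$ satisfies~(\ref{eqrepeats}) as well as
\begin{equation}\label{eqpos1}
R^*=O(\eps N),\qquad\max_{j\leq h}|D(0,j)-\Lambda(0,j)|=o(n).
\end{equation}

We claim that $S(0,h)\leq R(0,h)$.
Let $j'$ be a stale step, and let $j<j'$ be the last earlier step with $C_j=C_{j'}$.
After step $j$ the variable $v_j$ satisfies $C_j$, so $v_j$ must be flipped again before step $j'$.
The first such flip is a repeat.
It determines $j$ and hence $j'$, which proves the claim.

Together with~(\ref{eqrepeats}) and~(\ref{eqpos1}), the claim shows that $R(0,h)$ and $S(0,h)$ are $O(\eps N)$.
Thus, $\Lambda(0,j)=j+O(\eps N)$ for all $j\leq\min\{T,h\}$.
We insert this and Proposition~\ref{Prop_weight} into~(\ref{eqLambda}).
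Since $\sum_{i\leq j}(w_{i-1}-w(t_i-))=\Lambda(0,j)=O(h)$, replacing $w(t_i-)$ by $w_{i-1}$ costs only $O(h/N)=o(n)$.
We obtain
$$w_j=\rho N+\sum_{i=0}^{j-1}\left(\rho-1-\frac{w_i}N\right)+E_j,\qquad\mbox{where }E_0=0\mbox{ and }|E_j|=O(\eps N).$$
The numbers $z_j=w_j-(\rho-1)N-E_j$ satisfy $z_0=N$ and $z_j=(1-1/N)z_{j-1}-E_{j-1}/N$.
Hence, $z_j=(1-1/N)^jN+O(\eps N)$, that is,
\begin{equation}\label{eqODE}
w_j/N=\rho-1+\exp(-j/N)+O(\eps)\qquad\mbox{for all }j\leq\min\{T,h\}.
\end{equation}
If $\rho\leq1-K\eps$ with $K$ large, then the right hand side is negative for $j=h$.
Therefore, $T<h$.
As no step occurs after time $t_T$, (\ref{eqpos1}) yields $w_T=\Lambda(T,h)=o(n)$.
Thus, $\exp(-T/N)=1-\rho+O(\eps)$, and the theorem follows by taking logarithms.
\end{proof}

For $\rho>1$ we have to deal with exponentially many steps, by which time the algorithm may have seen the entire formula.
We therefore look only at the last $h-1$ steps, but from \emph{every} possible assignment.
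Let $\pr_\sigma$ refer to \Walksat\ started at $\sigma$.

\begin{proposition}\label{Prop_neg}
Under the assumptions of Theorem~\ref{Thm_neg}, let $\vartheta=\exp(-(1-\eta/2)\zeta(\min\{\rho,\rho_0\})N)$.
Then \whp
$$\pr[T<h\mid\PHI]\leq\vartheta\qquad\mbox{and}\qquad\max_\sigma\pr_\sigma[T=h-1\mid\PHI]\leq\vartheta.$$
\end{proposition}

The proof, in Section~\ref{Sec_neg}, performs $k^3$ runs from the same $\sigma$.
These runs soon explore nearly disjoint parts of $\cC$, so each of them must pay separately for halting.
The combined cost is large enough for a union bound over $\sigma$.

\medskip
\begin{proof}[Proof of Theorem~\ref{Thm_neg} (assuming Proposition~\ref{Prop_neg})]
Let $t\geq h$.
The Markov property after $t-h+1$ flips gives $\pr[T=t\mid\PHI]\leq\vartheta$.
Hence, $\pr[T\leq\omega\mid\PHI]\leq(1+\omega)\vartheta$, which implies the assertion.
\end{proof}

To prove Theorem~\ref{Thm_exp} we count trajectories backwards from the solutions.
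Let $U(\sigma)$ be the number of clauses of the formula that $\sigma$ does not satisfy, and let $\sigma^x$ be $\sigma$ with $x$ flipped.
The \emph{type} of $x$ under $\sigma$ is the pair $(a,b)$, where $a$ and $b$ count the clauses of the formula that contain $x$ and are unsatisfied under $\sigma$ and under $\sigma^x$, respectively.
Let
$$\varphi_u(a,b)=\pr[\Po(u)=a]\cdot\pr[\Po(\rho)=b].$$
We call $\sigma$ \emph{$(M,\kappa)$-typical} if either $u=U(\sigma)/N$ exceeds $2\rho$, or for all $0\leq a,b\leq M$ at least $(\varphi_u(a,b)-\kappa)n$ variables have type $(a,b)$.
A satisfying assignment is \emph{$(L,M,\kappa)$-good} if all assignments within Hamming distance $LN$ of it are $(M,\kappa)$-typical.
We prove the next two statements in Section~\ref{Sec_reverse}.

\begin{proposition}\label{Prop_good}
Fix $\rho>1$ and $\eta,L,M,\kappa>0$.
For $k$ large enough, \whp\ $\PHI$ has at least $2^n\exp(-(\rho+\eta)N)$ satisfying assignments that are $(L,M,\kappa)$-good.
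\end{proposition}

\begin{proposition}\label{Prop_paths}
For any $\rho>1$ and $\eta>0$ there are $L,M,\kappa>0$, independent of $k$, such that in any formula every $(L,M,\kappa)$-good satisfying assignment $\tau$ satisfies
$$\sum_\sigma\pr_\sigma[T\leq LN\mbox{ and the output is }\tau]\geq\exp((\rho-\zeta(\rho)-\eta)N).$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_exp} (assuming Propositions~\ref{Prop_good} and~\ref{Prop_paths})]
Apply both propositions with $\eta/2$ in place of $\eta$, sum over the good $\tau$, and divide by $2^n$.
For $k\geq L$ we have $LN\leq n$.
\end{proof}

\section{Proof of Proposition~\ref{Prop_repeats}}\label{Sec_repeats}

Let $F_j=W\cup\{v_1,\ldots,v_j\}$, so that $|F_j|\leq2h$.
We define sets $\emptyset=Z_{-1}\subset Z_0\subset Z_1\subset\cdots$ of clauses of the formula as follows.
\begin{quote}
Start with $Z_j=Z_{j-1}$.
While there is a clause outside $Z_j$ in which at least $2\gamma k$ positions hold variables from $F_j\cup V(Z_j)$, add the first such clause to $Z_j$.
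\end{quote}
We claim that
\begin{equation}\label{eqZ}
|Z_j|\leq2h/(\gamma k).
\end{equation}
Indeed, let $Z$ consist of the first $s\leq n/k^{3/2}$ clauses that entered $Z_j$.
Each of them contributed at most $(1-2\gamma)k$ new variables outside $F_j$.
By expansion,
$$(1-\gamma)ks\leq|V(Z)|\leq2h+(1-2\gamma)ks,$$
whence $s\leq2h/(\gamma k)$.
Since $2h/(\gamma k)+1\leq n/k^{3/2}$ for large $k$, this proves~(\ref{eqZ}).

Next, we let each clause \emph{own} some of its variables from the moment it enters $Z_j$.
By expansion and Hall's theorem, we can give each clause in $Z_j\setminus Z_{j-1}$ a set of $\lfloor(1-\gamma)k\rfloor$ of its variables so that these sets are pairwise disjoint.
As such a clause is not in $Z_{j-1}$, fewer than $2\gamma k$ of its variables lie in $V(Z_{j-1})$.
We discard these, and the clause owns the rest.
Thus, each clause in $Z_j$ owns at least $(1-4\gamma)k$ variables, no variable has two owners, and the ownership within $Z_j$ is determined by the first $j$ steps.

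Call step $j$ \emph{heavy} if $C_j\in Z_{j-1}$, and \emph{light} otherwise.
Call it \emph{bad} if it is a light repeat, or if it is heavy and $C_j$ does not own $v_j$.
Given the first $j-1$ steps and the clause $C_j$, the position is uniformly random.
Therefore, step $j$ is bad with conditional probability at most $4\gamma$.

\begin{lemma}\label{Lemma_charge}
If an interval of steps contains $B$ bad repeats, then it contains at most $2B+2h/(\gamma k)$ repeats.
\end{lemma}
\begin{proof}
A repeat that is not bad is a heavy step in which a clause flips a variable that it owns.
Consider all steps in the interval of the latter kind.
By~(\ref{eqZ}), at most $2h/(\gamma k)$ of them are the last such step of their clause in the interval.
Let $j$ be any of the others.

After step $j$ the variable $v_j$ satisfies $C_j$.
As $C_j$ is chosen again within the interval, $v_j$ is flipped again within the interval, for the first time in step $l$, say.
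Just before step $l$ the clause $C_j$ is still satisfied, so $C_l\neq C_j$.
Hence, $C_l$ does not own $v_l=v_j$, and step $l$ is a bad repeat, whether it is heavy or light.
The map $j\mapsto l$ is injective, because $j$ is the last step before $l$ that flips $v_l$.
Thus, at most $B+2h/(\gamma k)$ repeats in the interval are not bad.
\end{proof}

To complete the proof, let $B(s,s')$ count the steps in $(s,s']$ that are both stale and bad.
Whether step $j$ is stale is decided before the position is chosen.
Since $\eul^{-1}(1+4\gamma\eul^{2/\alpha})=2/\eul<1$, the sequence
$$\exp\left(\frac2\alpha B(s,s')-S(s,s')\right)\qquad(s'\geq s)$$
is a supermartingale.
By Markov's inequality and the union bound, with probability at least $1-h^2\eul^{-y}$ we have $2B(s,s')\leq\alpha(S(s,s')+y)$ for all $s<s'$.
The interval $(s,s']$ contains at most $R^*+B(s,s')$ bad repeats, so Lemma~\ref{Lemma_charge} yields~(\ref{eqrepeats}).
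\qed

\section{Proofs of Propositions~\ref{Prop_weight} and~\ref{Prop_int}}\label{Sec_weight}

\begin{proof}[Proof of Proposition~\ref{Prop_weight}]
Write $\ell=\ell_{t_j}$.
Step $j$ removes from the sum that defines $w$ the clauses of $\cU(\sigma_{j-1})$ that contain $v_j$, and it adds the clauses of $\cU(\sigma_j)$ that contain $v_j$.
Either set has $n^k-(n-1)^k\leq kn^{k-1}$ elements.
As $\lambda kn^{k-1}=\rho$, we get $|J_j|\leq\rho$.

Now suppose that $v_j\notin F=\{v_1,\ldots,v_{j-1}\}$.
Then the added clauses have been satisfied by $v_j$ at all earlier times.
Hence, they have $\ell(C)=0$ and contribute $\rho-o(1)$ in total.

To evaluate the removed weight, let $G(x)$ be the sum of $\eul^{-\ell(C)}$ over all $C\in\cU(\sigma_{j-1})$ whose first variable is $x$.
For $C\in\cU(\sigma_{j-1})$, $\ell(C)$ is the amount of time during which $\sigma(t)$ agreed with $\sigma_{j-1}$ on the variables of $C$.
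Therefore, $\ell(C)$ does not depend on the order of the positions, and $G(x)=G(v_j)$ for all $x\notin F$.
The clauses that contain $v_j$ more than once have total weight $o(1)$, so the removed weight is $\lambda kG(v_j)-o(1)$.
Furthermore, as $0\leq G(x)\leq n^{k-1}$ for all $x$,
$$\bigl|w(t_j-)-\lambda nG(v_j)\bigr|=\lambda\Bigl|\sum_{x\in F}(G(x)-G(v_j))\Bigr|\leq\lambda hn^{k-1}=\rho h/k.$$
Dividing by $N$ shows that the removed weight is $w(t_j-)/N+O(\rho h/n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_int}]
Let $\bar\ell_t(C)\in[0,\infty]$ be the sum of $\ell_t(C)$ and the total time for which $C$ was unsatisfied in the earlier runs.
Let $c_t(C)$ be the number of times $C$ has been chosen so far in all runs together, and let $X'_C$ be the multiplicity of $C$ in $\Psi$.
Given $(X_C)$, the likelihood of the record that generates $\cF_t$ is
$$\prod_{C\in\cC}\left(\frac{X_C+X_C'}k\right)^{c_t(C)}\exp\bigl(-(X_C+X_C')\,\bar\ell_t(C)\bigr),$$
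with the convention $0\cdot\infty=0$.
By Bayes' formula the $X_C$ remain independent given $\cF_t$.
If $C$ is not known, then $X'_C=c_t(C)=0$, and the conditional distribution of $X_C$ is $\Po(\lambda\eul^{-\bar\ell_t(C)})$.

Given the formula, such a clause is chosen at rate $X_C$ while it is unsatisfied.
Intensities with respect to a smaller filtration are obtained by taking conditional expectations~\cite[Chapter~II]{Bremaud}.
Hence, with respect to $(\cF_t)$, each position of each unknown $C\in\cU(\sigma(t))$ is chosen with intensity $\lambda\eul^{-\bar\ell_t(C)}/k$.
In particular,
$$w^*(t)=\lambda\sum_{C\in\cU(\sigma(t))\ \mathrm{unknown}}\exp(-\bar\ell_t(C))\leq w(t).$$

Over the whole run, one clause contributes at most $\lambda\int_0^\infty\eul^{-\ell}\dd\ell=\lambda$ to $\Lambda$.
Its contributions to $\Lambda(s,s')$ and $\Lambda^*(s,s')$ are equal unless it lies in $\cO_s$ or belongs to $\PPHI\wedge\Psi$.
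Since $\lambda\cdot2^kn=o(1)$, the first assertion follows.

For the second assertion, let $f(C)$ be the number of positions of $C$ that hold a variable flipped at some point in the run.
The integrated intensity of the fresh repeats is at most $(\lambda/k)\sum f(C)$, summed over all $C\in\cC$ that are ever unsatisfied in the run.
The clauses in $\cU(\sigma_0)$ contribute at most $khn^{k-1}$ to $\sum f(C)$.
Any other clause in the sum lies in $\cU(\sigma_j)$ and contains $v_j$ for some $j\leq h$.
For each $j$ these clauses contribute at most $kn^{k-1}(1+kh/n)$.
Hence,
$$\frac\lambda k\sum f(C)\leq\frac{\rho h}k\left(2+\frac hN\right)=O(\rho\eps N),$$
as claimed.
\end{proof}

\section{Proof of Proposition~\ref{Prop_neg}}\label{Sec_neg}

\emph{In this section the constants in $O(\cdot)$ may depend on $\eta$ and $\rho_0$.}

Let $\delta=\min\{\rho,\rho_0\}-1\geq K\eps$ and $\zeta=\zeta(1+\delta)$.
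We write the Poisson formula with parameter $\rho$ as $\PPHI\wedge\Psi$, where $\PPHI$ has parameter $1+\delta$ and $\Psi$ is an independent, possibly empty, Poisson formula.
The quantities $\lambda,w,\Lambda,\Lambda^*$ refer to $\PPHI$.
Thus, we use Propositions~\ref{Prop_weight} and~\ref{Prop_int} conditionally on $\Psi$ and with $1+\delta\leq\rho_0$ in place of $\rho$.
Set
$$q=\lceil10/\eta\rceil,\qquad\beta=\delta/q,\qquad\alpha=\frac1{12\rho_0q^2},\qquad\mu_i=1+i\beta,\qquad\psi_i=\psi(\mu_i)\quad(0\leq i\leq q).$$
By `expanding' we mean $\gamma$-expanding with $\gamma=\eul^{-2/\alpha}/4$.
Let $\xi=(1-1/q)\beta\sum_{i=1}^{q-1}\psi_i$.
Since $\psi$ is increasing, we have $\zeta-\beta\psi_q\leq\beta\sum_{i=1}^{q-1}\psi_i\leq\zeta$.
Hence, (\ref{eqzeta}) yields
\begin{equation}\label{eqxi}
(1-0.3\eta)\zeta\leq(1-3/q)\zeta\leq\xi\leq\zeta\leq\delta.
\end{equation}

We perform $p=k^3$ runs from one fixed assignment, as in Proposition~\ref{Prop_int}.
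Call a run \emph{deviant} if one of the following holds.
\begin{description}
\item[D1.] $R^*>\alpha\delta N$.
\item[D2.] $\Lambda^*(h/2,h)-(1+\beta/2)D(h/2,h)\geq\beta h/5$.
\item[D3.] There are $0\leq s_1\leq\cdots\leq s_q=h$ such that
$$\sum_{i=1}^{q-1}\psi_i\cdot\bigl(\Lambda^*(s_i,s_{i+1})-\mu_iD(s_i,s_{i+1})\bigr)\geq\xi N.$$
\end{description}
Whether a run is deviant is determined by $\Psi$, the earlier runs and the run itself.
We will show that deviant runs are unlikely, and that a run that halts is typically deviant.

\begin{lemma}\label{Lemma_deviant}
Given $\Psi$ and the earlier runs, a run is deviant with probability at most $n^q\exp(-\xi N)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Lemma_mart} with $\theta=2/\alpha$ to the fresh repeats.
By Proposition~\ref{Prop_int}, {\bf D1} has probability at most $\exp(-2\delta N+O(\eps N))\leq\exp(-\delta N)$, provided that $K$ is large.

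For $\mu>1$ and $\theta=-\mu\psi(\mu)$ we have $\eul^\theta=1-\psi(\mu)$, and thus
$$\theta D-(\eul^\theta-1)\Lambda^*=\psi(\mu)(\Lambda^*-\mu D).$$
Hence, by Lemma~\ref{Lemma_mart} for the fresh steps, {\bf D2} has probability at most $\exp(-\psi(1+\beta/2)\beta h/5)$.
Concavity gives $\psi(1+\beta/2)\geq\psi_q/(2q)$.
By~(\ref{eqzeta}), this probability is therefore at most $\exp(-\zeta h/(10q^2))\leq\exp(-\zeta N)$.

Finally, fix $s_1,\ldots,s_q$.
Let $\theta(t)=-\mu_i\psi_i$ for $t_{s_i}<t\leq t_{s_{i+1}}$ and $1\leq i<q$, and let $\theta(t)=0$ at all other times.
This process is predictable, so the inequality in {\bf D3} holds with probability at most $\exp(-\xi N)$.
There are at most $n^{q-1}$ choices of the $s_i$, and the lemma follows from~(\ref{eqxi}).
\end{proof}

\begin{lemma}\label{Lemma_halt}
Suppose that $\PPHI\wedge\Psi$ is expanding and that a run satisfies~(\ref{eqrepeats}) with $y=\delta N$.
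Then the run is deviant in each of the following cases.
\begin{enumerate}
\item[a.] It is the first run, and $T<h$.
\item[b.] $T=h-1$ and $\lambda|\cO_{h/2}|\leq\eps N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that {\bf D1} fails.
Let $s_0=0$ in case~a and $s_0=h/2$ in case~b.
In either case $w_h=0$ and $\lambda|\cO_{s_0}|\leq\eps N$.

Let $1\leq i<q$ and $s_0\leq s\leq s'\leq h$, and suppose that $w_j<(\delta-i\beta)N$ for all $j>s$.
We claim that
\begin{equation}\label{eqlevel}
\Lambda^*(s,s')\geq w_s-w_{s'}+\mu_iD(s,s')+i\beta S(s,s')-\beta N/q.
\end{equation}
Indeed, if step $j>s+1$ is not a repeat, then $w(t_j-)\leq w_{j-1}<(\delta-i\beta)N$, and Proposition~\ref{Prop_weight} gives $J_j\geq\mu_i-O(h/n)$.
Every other step satisfies $J_j\geq-\rho_0\geq\mu_i-2\rho_0$.
Omitting the arguments $(s,s')$, we obtain from~(\ref{eqLambda}) and Proposition~\ref{Prop_int} that
$$\Lambda^*\geq w_s-w_{s'}+\mu_i(D+S)-2\rho_0R-O(\eps N).$$
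By~(\ref{eqrepeats}) and the failure of {\bf D1},
$$2\rho_0R\leq2\rho_0\alpha S+6\rho_0\alpha\delta N+O(\eps N)\leq S+\beta N/(2q)+O(\eps N).$$
For large $K$ the terms $O(\eps N)$ add up to at most $\beta N/(2q)$.
This proves~(\ref{eqlevel}).

Suppose first that $w_j<(\delta-\beta)N$ for all $j\geq s_0$.
As $w_0=(1+\delta)N$, we are in case~b, and the interval $(h/2,h]$ contains $h/2-1$ steps.
Then~(\ref{eqlevel}) with $i=1$ gives
$$\Lambda^*(h/2,h)-(1+\beta/2)D(h/2,h)\geq\frac\beta2\left(\frac h2-1\right)-\frac{\beta N}q\geq\frac{\beta h}5,$$
which is {\bf D2}.

Otherwise, for $1\leq i<q$ let $s_i$ be the last index $j\geq s_0$ with $w_j\geq(\delta-i\beta)N$, and let $s_q=h$.
Then $s_1\leq\cdots\leq s_q$, and~(\ref{eqlevel}) applies to each pair $(s_i,s_{i+1})$.
Summation by parts, with $\psi_0=w_h=0$, yields
$$\sum_{i=1}^{q-1}\psi_i(w_{s_i}-w_{s_{i+1}})=\sum_{i=1}^{q-1}(\psi_i-\psi_{i-1})w_{s_i}\geq\beta N\sum_{i=1}^{q-1}(\psi_i-\psi_{i-1})(q-i)=\beta N\sum_{i=1}^{q-1}\psi_i.$$
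Multiplying~(\ref{eqlevel}) by $\psi_i$ and summing over $i$, we obtain {\bf D3}.
\end{proof}

\begin{lemma}\label{Lemma_overlap}
Given an expanding formula and the earlier runs, the probability that a run has $T=h-1$ and $\lambda|\cO_{h/2}|>\eps N$ is at most $ph^2\exp(-\delta N)$.
\end{lemma}
\begin{proof}
Fix one earlier run, and let $W$ be the set of variables that it flipped.
We apply Proposition~\ref{Prop_repeats} to the present run with this $W$, with $y=\delta N$, and with $\cK=\cC$, so that there are no fresh steps.
With probability at least $1-h^2\exp(-\delta N)$ the number $R$ of repeats with respect to $W$ satisfies
$$R\leq\alpha(h+\delta N)+O(h/k)\leq h/12.$$

Assume this and $T=h-1$.
Let $A$ be the set of variables outside $W$ that the present run flips exactly once, and within its first $h/2$ steps.
Let $B$ be the set of variables in $W$ that it flips.
Then $|A|\geq h/2-2R$ and $|B|\leq R$.

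Consider a clause that is unsatisfied at some time in the earlier run and at some time $t\geq t_{h/2}$ in the present run.
It contains no variable from $A$, because such a variable has different values at these two times.
A variable outside $B$ keeps its initial value throughout one of the two runs, so it can occur with only one sign.
Hence, the number of such clauses is at most
$$(n-|A|+|B|)^k\leq(n-h/4)^k\leq n^k\exp(-h/(4N))\leq n^kk^{-5}.$$
If this bound holds for all earlier runs, then $\lambda|\cO_{h/2}|\leq p\rho_0Nk^{-5}\leq\eps N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_neg}]
Fix $\sigma$.
Let $\mathcal B_\sigma$ be the event that the formula is expanding and that $\pr_\sigma[T=h-1]>\vartheta$ on this formula.
Perform $p$ runs from $\sigma$.
Condition on $\PPHI$ and $\Psi$ such that $\mathcal B_\sigma$ occurs.
By Proposition~\ref{Prop_repeats} and Lemmas~\ref{Lemma_halt} and~\ref{Lemma_overlap}, whatever the earlier runs did, each run is deviant with probability at least
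$$\vartheta-(p+1)h^2\exp(-\delta N)\geq\vartheta/2.$$
Hence, all $p$ runs are deviant with unconditional probability at least $\pr[\mathcal B_\sigma](\vartheta/2)^p$.
On the other hand, Lemma~\ref{Lemma_deviant} bounds this probability by $(n^q\exp(-\xi N))^p$.
By~(\ref{eqxi}),
$$\pr[\mathcal B_\sigma]\leq\left(2n^q\exp(-\xi N)/\vartheta\right)^p\leq\exp(-\eta\zeta Np/6)\leq3^{-n}.$$
The last inequality holds for large $k$, because~(\ref{eqzeta}) gives $\zeta Np=\zeta k^2n\geq K^2n\ln^4k/(2\rho_0)$.
The union bound over the $2^n$ assignments, (\ref{eqPoisson}) and Lemma~\ref{Lemma_exp} now yield the second assertion.

For the first assertion, consider a single run.
By Proposition~\ref{Prop_repeats}, Lemmas~\ref{Lemma_deviant} and~\ref{Lemma_halt}, and~(\ref{eqPoisson}), for any fixed initial assignment
$$\pr[\PHI\mbox{ is expanding and }T<h]\leq n\left(n^q\exp(-\xi N)+h^2\exp(-\delta N)\right)=o(\vartheta).$$
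The same bound holds for a random initial assignment that is independent of $\PHI$.
Markov's inequality and Lemma~\ref{Lemma_exp} complete the proof.
\end{proof}

\section{Proofs of Propositions~\ref{Prop_good} and~\ref{Prop_paths}}\label{Sec_reverse}

\begin{proof}[Proof of Proposition~\ref{Prop_good}]
Fix $\sigma$ and consider $\PPHI$.
The sets $\{C\in\cU(\sigma^x):x\mbox{ occurs in }C\}$, $x\in V$, are disjoint from one another and from $\cU(\sigma)$.
Hence, the second coordinates of the types are independent $\Po(\rho-o(1))$ variables, and they are independent of the unsatisfied clauses.
Given $U(\sigma)=uN\leq2\rho N$, the $un$ positions of the unsatisfied clauses hold independent uniform variables.

The number of variables of type $(a,b)$ therefore has conditional mean $(\varphi_u(a,b)+o(1))n$.
It is a function of at most $(2\rho+1)n$ independent random variables, each of which affects it by at most two.
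By the bounded differences inequality~\cite[Section~2.4]{JLR}, $\sigma$ fails to be typical with probability at most $\exp(-cn)$, where $c=c(\rho,\kappa)>0$ does not depend on $k$.

By~(\ref{eqPoisson}) and Markov's inequality, \whp\ $\PHI$ has at most $2^n\exp(-cn/2)$ assignments that are not typical.
For large $k$, a Hamming ball of radius $LN$ has at most $(\eul k/L)^{LN}\leq\exp(cn/4)$ elements.
Thus, at most $2^n\exp(-cn/4)$ satisfying assignments fail to be good.
For large $k$ this is negligible against the $2^n\exp(-(\rho+\eta/2)N)$ satisfying assignments that Theorem~\ref{Thm_count} provides.
\end{proof}

For Proposition~\ref{Prop_paths} we need a second expression for $\zeta$.
For $u>0$ the function
$$f_u(\theta)=\theta+\rho(\eul^{-\theta}-1)+u(\eul^\theta-1)$$
is strictly convex with $f_u(0)=0$ and $f_u'(0)=1+u-\rho$.
Let $\theta_*(u)\geq0$ be its largest zero, and set $g(u)=\ln(\rho/u)-\theta_*(u)$.

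\begin{lemma}\label{Lemma_integral}
The function $\theta_*$ is bounded and continuous, and $\int_0^\rho g(u)\dd u=\rho-\zeta(\rho)$.
\end{lemma}
\begin{proof}
We have $\theta_*(u)=0$ for $u\geq\rho-1$.
For $1<\mu<\rho$ let $\psi=\psi(\mu)$, $u=(\rho-\mu)(1-\psi)$ and $\theta=\mu\psi=-\ln(1-\psi)$.
Then $f_u(\theta)=\mu\psi-\rho\psi+(\rho-\mu)\psi=0$, and thus $\theta=\theta_*(u)$.
As $\mu$ increases from $1$ to $\rho$, $u$ decreases continuously from $\rho-1$ to $0$, while $\theta$ increases continuously from $0$ to $\rho\psi(\rho)$.
Integrating by parts twice, we get
$$\int_0^{\rho-1}\theta_*(u)\dd u=\int_{\mu=1}^\rho u\dd\theta=\int_{\mu=1}^\rho(\rho-\mu)\dd\psi=\zeta(\rho).$$
Finally, $\int_0^\rho\ln(\rho/u)\dd u=\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_paths}]
If $x$ has type $(a,b)$ under $\sigma$ with $b\geq1$, then $U(\sigma^x)=U(\sigma)+b-a$, and \Walksat\ moves from $\sigma^x$ to $\sigma$ with probability at least $b/(kU(\sigma^x))$.
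Consider paths that start at $\tau$ and consist of at most $LN$ such flips.
Define the \emph{mass} of a path as the product of the numbers $b/(kU(\sigma^x))$ along it.
The reversals of distinct paths are distinct trajectories of \Walksat\ that halt at $\tau$.
It thus suffices to exhibit paths of total mass at least $\exp((\rho-\zeta(\rho)-\eta)N)$.

Let $0<\nu\leq\rho\eul^{-\rho-1}/4$ be small.
For $u\in[\nu,\rho]$ put $\theta=\theta_*(u)+\nu$, so that $f_u(\theta)>0$ and $f_u'(\theta)>0$.
Let $\pi_u$ be the distribution of a pair $(a,b)$ in which $a$ and $b-1$ are independent Poisson variables with means $\rho\eul^{-\theta}$ and $u\eul^\theta$.
Substituting the Poisson probabilities, we find that for all $a\geq0$ and $b\geq1$,
\begin{equation}\label{eqtilt}
\frac{b\,\varphi_u(a,b)}u=\pi_u(a,b)\exp\bigl((b-a)(g(u)-\nu)+f_u(\theta)\bigr)\geq\pi_u(a,b)\exp\bigl((b-a)(g(u)-\nu)\bigr).
\end{equation}
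The mean of $b-a$ under $\pi_u$ is $f_u'(\theta)$.
By continuity it is at least $2d$ on $[\nu,\rho]$ for some $d>0$.

We now fix the parameters, none of which depends on $k$.
Let $L=1+2\rho/d$, and let $\pi_u^M$ be $\pi_u$ conditioned on $a,b\leq M$.
Choose $M\geq1$ so large that for all $u\in[\nu,\rho]$ this condition has probability at least $\eul^{-\nu/L}$, and $b-a$ has mean at least $d$ under $\pi_u^M$.
Then choose $0<\kappa\leq\nu$ such that $\varphi_u(a,b)-\kappa\geq\eul^{-\nu/L}\varphi_u(a,b)$ for all $u\in[\nu,\rho]$ and $a,b\leq M$.
As $\tau$ is good, all assignments on our paths are typical.

Each path begins with $\lceil2\nu N\rceil$ flips of type $(0,1)$, each of which increases $U$ by one.
For each of these flips there are at least $(\rho\eul^{-\rho-1}-\kappa)n\geq3\nu n$ choices, and $kU\leq3\nu n$ afterwards.
Hence, these initial segments have total mass at least one.

Next, suppose that a path has reached $U=uN$ with $u\in[\nu,\rho]$, and let $0\leq a\leq M$ and $1\leq b\leq M$.
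By~(\ref{eqtilt}), extending the path by all possible flips of type $(a,b)$ multiplies its mass by at least
\begin{equation}\label{eqextend}
\frac{(\varphi_u(a,b)-\kappa)\,nb}{k(uN+b-a)}\geq\eul^{-3\nu/L}\,\pi_u^M(a,b)\exp\bigl((b-a)(g(u)-\nu)\bigr).
\end{equation}
Let $(U_i)$ be the Markov chain that starts at $\lceil2\nu N\rceil$, moves by $b-a$ with $(a,b)$ drawn from $\pi^M_{U_i/N}$, and stops on leaving $[\nu N,\rho N]$.
Its jumps are bounded by $M$ and its drift is at least $d$.
By Azuma's inequality, with probability $1-o(1)$ it leaves through the upper end within $2\rho N/d$ steps.
In that case the uniform continuity of $g$ on $[\nu,\rho+1]$ gives
$$\sum_i(U_{i+1}-U_i)\bigl(g(U_i/N)-\nu\bigr)=N\int_{2\nu}^\rho(g(u)-\nu)\dd u+o(n).$$
We multiply~(\ref{eqextend}) along each such sequence of types and sum over these sequences.
The resulting paths are distinct, have length at most $LN$, and have total mass at least
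$$\exp\left(N\int_{2\nu}^\rho(g(u)-\nu)\dd u-3\nu N-o(n)\right).$$
By Lemma~\ref{Lemma_integral} this exceeds $\exp((\rho-\zeta(\rho)-\eta)N)$ if $\nu$ is small enough.
\end{proof}

\end{document}
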